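\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem}
\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{organization}{Organization}
\newtheorem*{conventions}{Conventions and notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Hilb}{Hilb}
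\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}

\title[Growth of the number of components of Hilbert schemes]
{Growth of the number of components of\\ Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the irreducible components of the variety of complex commutative
algebras of dimension $n$, or equivalently of the Hilbert scheme of $n$
points in $\A^n$. We show that their number is $\exp(n^{7/3+o(1)})$.
For the upper bound, we prove that associativity becomes a linear condition
once $O(n^{7/3})$ parameters are fixed, and apply a B\'ezout inequality.
For the lower bound, we start from Enomoto's count of isolated submodules of
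Kronecker modules. We realize this count on an explicit module and encode
many independent choices of a submodule in one graded algebra. Finally, we
show that components of varieties of graded algebras of bounded top degree
give components of the Hilbert scheme, with only a constant factor lost in
the number of points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A commutative algebra of dimension $n$ is given by $n^3$ structure
constants subject to linear and quadratic equations. Let $\Com_n$ be the
variety of commutative associative products on $\C^n$ that have a unit,
and let $c(n)$ be the number of its irreducible components. For $m\geq n$,
this is also the number of irreducible components of the Hilbert scheme
$\Hilb^n(\A^m)$. Indeed, the products together with an $m$-tuple of
algebra generators form an open subset of $\Com_n\times(\C^n)^m$ that meets
every fiber, and this open subset is a principal $\GL_n$-bundle over
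$\Hilb^n(\A^m)$.

Iarrobino discovered that $c(n)>1$ for large $n$ \cite{Iarrobino}. It is
known that $c(n)=1$ for $n\leq7$ and that $c(8)=2$ \cite{IE,CEVV}. Many
further components have been constructed, for example by Shafarevich
\cite{Shafarevich}, Jelisiejew \cite{JelElementary}, and Satriano and Staal
\cite{SS}. The dimension of $\Com_n$ is asymptotic to $\frac2{27}n^3$
\cite{Neretin,Poonen,BM}. The number of components is much less understood.

\begin{question}\label{ques:growth}
How fast does $c(n)$ grow?
\end{question}

The corresponding problem for associative algebras was studied by Mazzola,
who placed the number of components between $\exp(n)$ and $\exp(n^4)$
\cite{Mazzola}; see also the survey \cite{Makhlouf}. In the commutative
case, the B\'ezout inequality gives $c(n)\leq2^{n^3}$. We know of no
published upper bound with a smaller power of $n$ in the exponent, and of no
published lower bound of the form $\exp(n^{1+\varepsilon})$. Our main result
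determines the correct power.

\begin{theoremi}[= Theorems~\ref{thm:upper} and~\ref{thm:lower}]
There are constants $C_1,C_2>0$ such that, for all sufficiently large $n$,
\[
 C_1n^{7/3}\leq\log c(n)\leq C_2n^{7/3}\log n.
\]
\end{theoremi}

Thus $c(n)=\exp(n^{7/3+o(1)})$. In particular, $c(n)$ eventually exceeds
both $n!$ and $2^{n^2}$. We do not decide whether the factor $\log n$ is
necessary.

The idea of the proof comes from Enomoto's work on brick chain filtrations
\cite{Enomoto}. He calls a submodule $U\subseteq M$ \emph{solid} if
$\Hom(U,M/U)=0$, and observes that solid submodules are isolated points of
the variety of submodules. The B\'ezout inequality then bounds their number
by $\exp(O(d^2))$ for modules of dimension $d$. He shows that this order is
attained by general representations of the three-arrow Kronecker quiver,
using the Schubert calculus of Crawley-Boevey \cite{CB} and of Derksen,
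Schofield and Weyman \cite{DSW}. We use both halves of this argument.

For the upper bound, B\'ezout's inequality cannot be applied directly,
since there are $n^3$ variables. We show that only $O(n^{7/3})$ parameters
need to occur nonlinearly. The plan of describing a product through a small
amount of data goes back to Sims \cite{Sims}. The new input is
Proposition~\ref{prop:isotropic}, which uses commutativity in an essential
way.

For the lower bound, a general Kronecker module is of no use, since its
submodules can be permuted as the module varies. We replace it by an
explicit module built from osculating subspaces of the rational normal
curve. The transversality theorem of Mukhin, Tarasov and Varchenko
\cite{MTV} shows that this module has as many solid submodules of the
required dimension vector as a general one. A commutative algebra of
dimension $O(\ell^3)$ can then record $\ell$ independent choices of a solid
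submodule in a module of dimension $5\ell^3$. Each choice has
$\exp(\Omega(\ell^6))$ possibilities.

To state the result, let $H=H_0\oplus\cdots\oplus H_D$ be a graded vector
space with $H_0=\C$. Write $\Com(H)$ for the variety of graded commutative
associative products on $H$ with unit $1\in H_0$. We do not require
generation in degree one. Let $\irr(X)$ denote the number of irreducible
components of a variety $X$.

\begin{theoremi}[= Theorem~\ref{thm:graded}]
For every $\ell\geq1$ there is a graded space $H$ in degrees $0,\ldots,57$
such that $\dim H=O(\ell^3)$ and
\[
 \log\irr(\Com(H))\geq(1-\log2)\ell^7-O(\ell^6).
\]
\end{theoremi}

A graded algebra may have deformations that destroy the grading, and these
can join different components. Our last result removes this difficulty.

\begin{theoremi}[= Theorem~\ref{thm:ungraded}]
For every $D$ there is a constant $\kappa$ with the following property.
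If $H$ lies in degrees $0,\ldots,D$, then there is $n\leq\kappa\dim H$ with
\[
 c(n)\geq3^{-2n^2}\irr(\Com(H)).
\]
\end{theoremi}

The closest earlier results are those of Erman \cite{Erman} and Jelisiejew
\cite{JelPathologies} on Murphy's law for Hilbert schemes of points. We
follow Iarrobino and Emsalem \cite{IE} and Jelisiejew
\cite{JelElementary,JelPathologies} in passing to algebras without
deformations of negative degree. Jelisiejew's construction of such algebras
increases the dimension by a factor that grows with the number of
generators, which is too much for Theorem~A. Ours uses only four new
variables, and rests on Schlessinger's rigidity argument for quotient
singularities \cite{Schlessinger}.

\begin{organization}
Section~\ref{sec:bezout} collects the consequences of B\'ezout's inequality
that we need. Section~\ref{sec:upper} proves the upper bound.
Section~\ref{sec:kronecker} turns solid submodules into open orbits of
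systems of matrix equations. Section~\ref{sec:graded} encodes these systems
in graded algebras and proves Theorem~B. Section~\ref{sec:ungraded} proves
Theorem~C and the lower bound.
\end{organization}

\begin{conventions}
We work over $\C$, and $\log$ is the natural logarithm. Varieties may be
reducible. The word \emph{open} refers to the Zariski topology, and
\emph{close} to the Euclidean topology. A constructible set containing a
Euclidean neighborhood of a point contains a Zariski neighborhood of it.
The group $\GL_n$ acts on products by $(g\mu)(x,y)=g\mu(g^{-1}x,g^{-1}y)$.
A commutative associative product has a unit exactly when some
multiplication operator is invertible, so having a unit is an open
condition. For subspaces $E,F$, we write $EF$ for the span of all products.
\end{conventions}

\section{Counting components by the B\'ezout inequality}\label{sec:bezout}

We give an upper bound for systems in which most variables occur linearly.
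We then use it to compare a variety of products with a linear section.

\begin{lemma}\label{lem:bezout}
Let $Y\subseteq\A^r\times\A^{r'}$ be the zero set of polynomials of degree
at most $\delta\geq1$ in the first $r$ variables and of degree at most one
in the last $r'$ variables. Then $\irr(Y)\leq\binom{r+r'}r\delta^r$.
\end{lemma}

\begin{proof}
The monomials of bidegree at most $(\delta,1)$ embed $\A^r\times\A^{r'}$
as an affine chart $Z$ of a Segre--Veronese variety, which has degree
$\binom{r+r'}r\delta^r$. This identifies $Y$ with the intersection of $Z$
and an affine subspace. By the B\'ezout inequality
\cite[Theorem~1]{Heintz}, the degrees of the components of this
intersection add up to at most $\deg Z$.
\end{proof}

The next lemma lets us work with normal forms without proving that they
are unique.

\begin{lemma}\label{lem:trans}
Let $\Gamma\subseteq\GL_n$ be a subgroup defined by equations of degree one
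in the matrix entries. Let $X$ be a $\Gamma$-stable locally closed set of
products on $\C^n$, and let $\cL$ be an affine subspace of the space of
products. Suppose that $\cO_1,\ldots,\cO_k$ are pairwise disjoint open
subsets of $X\cap\cL$ and that each $\Gamma\cO_i$ has nonempty interior in
$X$. Then $\irr(X)\geq3^{-2n^2}k$.
\end{lemma}

\begin{proof}
Assign to each $i$ a component of $X$ that meets the interior of
$\Gamma\cO_i$. If one component is assigned to $k'$ indices, then it
contains a point $\mu$ lying in all $k'$ of the sets $\Gamma\cO_i$.
The variety
\[
 \{(g,g^{-1})\mid g\in\Gamma,\ g\mu\in\cL\}\subseteq\A^{2n^2}
\]
is defined by equations of degree at most three, so it has at most
$3^{2n^2}$ components by Lemma~\ref{lem:bezout}. The conditions
$g\mu\in\cO_i$ define $k'$ pairwise disjoint nonempty open subsets of it.
Hence $k'\leq3^{2n^2}$.
\end{proof}

For a component $Z$ of a variety, write $Z^\circ$ for the set of points of
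$Z$ lying on no other component. These sets are open, nonempty and pairwise
disjoint.

\begin{lemma}\label{lem:padding}
If $n'\geq n$, then $c(n')\geq3^{-2n'^2}c(n)$.
\end{lemma}

\begin{proof}
Let $\cL$ consist of the direct products of a product on $\C^n$ with the
algebra $\C^{n'-n}$. Then $\Com_{n'}\cap\cL$ is a copy of $\Com_n$.
An algebra close to a point of this copy has orthogonal idempotents of rank
one close to those of $\C^{n'-n}$. A change of basis close to the identity
therefore moves it into $\cL$. Apply Lemma~\ref{lem:trans} to the sets
$Z^\circ$, where $Z$ runs over the components of $\Com_n$.
\end{proof}

\section{An upper bound for the number of components}\label{sec:upper}

We first show that, apart from a few exceptional directions, the values of
a bilinear map are spanned by few products. Applying this twice to a
commutative algebra, we describe its product modulo an isotropic subspace
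by $O(n^{7/3})$ parameters. Associativity is then linear in the remaining
variables.

\subsection{Spanning the values of a bilinear map}

The differentiation in the following proof is in the spirit of Flanders'
argument for spaces of matrices of bounded rank \cite{Flanders}, and of the
comparison of geometric rank with slice rank \cite{CM}. We need separate
bounds for the two arguments of the map.

\begin{lemma}\label{lem:bilinear}
Let $E\times F\to Z$ be a bilinear map, written as a product. Let
$a\leq b$ be positive integers with $ab>\dim Z$. There are subspaces
$V,E'\subseteq E$, $\ Y,F'\subseteq F$ and $W\subseteq Z$ with
\[
 \dim V\leq a,\quad\dim Y\leq b,\quad\dim W\leq2b,\quad
 \dim E/E'\leq a,\quad\dim F/F'\leq b,
\]
such that the following hold.
\begin{enumerate}
\item If $\lambda\in Z^*$ vanishes on $VY$, then the bilinear form
$(x,y)\mapsto\lambda(xy)$ on $E\times F$ has rank less than $2b$.
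\item One has $E'F'\subseteq VY+W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $V$ and $Y$ to be spanned by general tuples $v_1,\ldots,v_a$ and
$y_1,\ldots,y_b$.

(1) Fix $\lambda$ whose form has rank $r\geq2b$. The tuples $(v_i)$ for
which the functionals $\lambda(v_i\,\cdot)$ span a space of dimension $a'$
form a set of codimension $(a-a')(r-a')$. For such a tuple, the equations
$\lambda(v_iy_j)=0$ impose $a'b$ independent linear conditions on $(y_j)$.
Since $r-a'\geq b$, the solutions have codimension at least $ab$ in
$E^a\times F^b$. As $\lambda$ varies in a set of dimension less than $ab$,
a general pair of tuples is a solution for no such $\lambda$.

(2) Add two further vectors $v_0,y_0$. The $(a+1)(b+1)$ products $v_iy_j$
are linearly dependent over the function field of $E^{a+1}\times F^{b+1}$.
After permuting the variables, we obtain an identity
\[
 v_0y_0=\sum_{(i,j)\ne(0,0)}c_{ij}v_iy_j
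\]
with rational functions $c_{ij}$. Choose a point where these functions are
regular and (1) holds. Keep $v_i,y_j$ fixed for $i,j\geq1$, and regard
\[
 q=\sum_{i\geq1}c_{i0}v_i\in V,\qquad p=\sum_{j\geq1}c_{0j}y_j\in Y
\]
as functions of $(v_0,y_0)$. The identity gives
\begin{equation}\label{eq:vanish}
 (v_0-q)(y_0-p)\in VY.
\end{equation}
Let $\bar v,\bar y$ be the values of $v_0-q$ and $y_0-p$ at the chosen
point, and put $W=V\bar y+\bar vY$. Differentiate \eqref{eq:vanish} in a
direction $u\in E$ for $v_0$ and a direction $z\in F$ for $y_0$. Writing
subscripts for derivatives at the chosen point, we get
\[
 (u-q_u)(z-p_z)+q_zp_u-q_{uz}\bar y-\bar vp_{uz}\in VY.
\]
Thus $(u-q_u)(z-p_z)\in VY+W$. Let $E'$ and $F'$ be the kernels of the
linear maps $u\mapsto q_u\in V$ and $z\mapsto p_z\in Y$.
\end{proof}

\subsection{The product modulo an isotropic subspace}

Put $T=\C^n\oplus(\C^n)^*$, with the nondegenerate symmetric form
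$\langle(x,\lambda),(x',\lambda')\rangle=\lambda(x')+\lambda'(x)$.
A commutative product $\mu$ on $\C^n$ induces the product
\[
 (x,\lambda)(x',\lambda')=(xx',\,x\lambda'+x'\lambda),
 \qquad(x\lambda)(y)=\lambda(xy),
\]
on $T$. This product depends linearly on $\mu$, and $\langle xy,z\rangle$
is symmetric in $x,y,z\in T$. The product $\mu$ is associative if and only
if the product on $T$ is. By nondegeneracy, this is equivalent to
\begin{equation}\label{eq:assoc}
 \langle xy,zw\rangle=\langle xz,yw\rangle\qquad(x,y,z,w\in T).
\end{equation}

\begin{proposition}\label{prop:isotropic}
For each $n$ there is a polynomial map $\xi\mapsto\beta_\xi$ from an affine
space of dimension $O(n^{7/3})$ to the bilinear maps $T\times T\to T$, of
degree bounded independently of $n$, with the following property. For every
$\mu\in\Com_n$ there are $\xi$ and a subspace $I\subseteq T$ such that
\[
 \langle I,I\rangle=0,\qquad xy-\beta_\xi(x,y)\in I\quad(x,y\in T).
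\]
\end{proposition}

\begin{proof}
Put $a=\lfloor(2n)^{1/3}\rfloor+1$ and $b=a^2$, so that $\dim T<ab=a^3$.
We will attach several tensors to each $\mu\in\Com_n$. Call such a tensor
\emph{small} if it is a value of a polynomial map that depends only on $n$,
has $O(a^7)$ variables and has bounded degree. Any array with $O(a^7)$
entries is small, after padding with zeros. This includes a tuple of $O(a)$
endomorphisms of $T$ and a tuple of $O(b^2)$ vectors of $T$. Sums and
contractions of boundedly many small tensors are small. We extend maps
defined on subspaces of $T$ by means of projections, which are small.

\textbf{Step 1: choose the subspaces.}
Apply Lemma~\ref{lem:bilinear} to $T\times T\to T$ and then to the
restriction $E_1\times F_1\to T$. This gives
\[
 E_1F_1\subseteq V_1Y_1+W_1,\qquad E_2F_2\subseteq V_2Y_2+W_2,
\]
where $V_2,E_2\subseteq E_1$ and $F_2\subseteq F_1$. Choose complements
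$T=V_3\oplus E_2=Y_3\oplus F_2$, and put
\[
 V=V_1+V_2+V_3,\qquad Y=Y_1+Y_2+Y_3+W_1.
\]
Then $\dim V\leq4a$ and $\dim Y\leq6b$. Hence the restrictions of the
product to $V\times T$ and to $Y\times Y$ are small. Put $J=V_2Y_2$ and
$I=J\cap J^\perp$.

\textbf{Step 2: compute the pairing of $E_2F_2$ with $J$.}
Let $v_1,\ldots,v_a$ span $V_1$. Choose linear maps $\sigma_0:T\to W_1$ and
$\sigma_1,\ldots,\sigma_a:T\to Y_1$ such that
$h=\sigma_0(h)+\sum_iv_i\sigma_i(h)$ for $h\in V_1Y_1+W_1$.
Let $u\in E_2$, $z\in F_2$, $v\in V_2$ and $y\in Y_2$. Since
$vz\in E_1F_1$, equation \eqref{eq:assoc} gives
\[
 \langle uz,vy\rangle=\langle vz,uy\rangle
 =\langle u,\sigma_0(vz)y\rangle
   +\sum_{i=1}^a\langle v_iu,\sigma_i(vz)y\rangle.
\]
Every product on the right is taken in $V\times T$ or in $Y\times Y$.
Therefore the tensor $\langle uz,vy\rangle$ is small.

\textbf{Step 3: describe the product on $E_2\times F_2$.}
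Let $w_1,\ldots,w_k$ be a basis of a complement of $J$ in $J+W_2$, so that
$k\leq2b$. Choose dual functionals $\lambda_i\in T^*$ vanishing on $J$, and
write
\[
 uz=j(u,z)+\sum_{i=1}^k\lambda_i(uz)w_i,\qquad j(u,z)\in J.
\]
Each form $\lambda_i(uz)$ has rank less than $2b$ by
Lemma~\ref{lem:bilinear}(1). The sum is thus described by $O(b^2)$ vectors
and covectors, and is small. By Step~2, the tensor
$\langle j(u,z),vy\rangle$ is small as well.

Let $v$ and $y$ run through spanning tuples of $V_2$ and $Y_2$ of lengths
$a$ and $b$. Pairing with the products $vy$ gives a linear map
$\omega:J\to\C^{ab}$ with kernel $I$. Choose a linear map
$\omega':\C^{ab}\to J$ with $\omega\omega'\omega=\omega$. Then
$\omega'\omega j$ is small and is congruent to $j$ modulo $I$. So the
product on $E_2\times F_2$ is congruent modulo $I$ to a small tensor.

\textbf{Step 4: describe the product on $T\times T$.}
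Let $e',f'$ be the projections onto $V_3,Y_3$ along $E_2,F_2$, and put
$e=1-e'$ and $f=1-f'$. By commutativity,
\[
 xz=(ex)(fz)+(ef'z)(fx)+(e'x)(fz)+(e'f'z)(fx)+(f'x)(f'z).
\]
Step~3 applies to the first two terms, and the other three are small by
Step~1.
\end{proof}

\begin{theorem}\label{thm:upper}
One has $\log c(n)=O(n^{7/3}\log n)$.
\end{theorem}

\begin{proof}
For a commutative product $\mu$ and a parameter $\xi$, put
\[
 Q(x,y,z,w)=\langle xy,\beta_\xi(z,w)\rangle
  +\langle\beta_\xi(x,y),zw\rangle
  -\langle\beta_\xi(x,y),\beta_\xi(z,w)\rangle.
\]
Let $X$ be the variety of triples $(\mu,\xi,\Pi)$, where $\mu$ is
commutative and $\Pi\in\End T$, such that
\[
 \langle\Pi x,\Pi y\rangle=0,\qquad
 (1-\Pi)\bigl(xy-\beta_\xi(x,y)\bigr)=0,\qquad
 Q(x,y,z,w)=Q(x,z,y,w)
\]
for all $x,y,z,w\in T$. The first two equations imply that
$Q(x,y,z,w)=\langle xy,zw\rangle$. Given these, the third is
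\eqref{eq:assoc}. Thus $\mu$ is associative at every point of $X$.
Conversely, Proposition~\ref{prop:isotropic} shows that every
$\mu\in\Com_n$ occurs, with $\Pi$ a projection onto $I$. Hence $\Com_n$ is
the image of an open subset of $X$, and $c(n)\leq\irr(X)$.

The equations of $X$ have degree at most one in the $n^3$ coordinates of
$\mu$. They have bounded degree $\delta$ in the $r=O(n^{7/3})$ coordinates
of $(\xi,\Pi)$. Lemma~\ref{lem:bezout} gives
$\irr(X)\leq(\delta(r+n^3))^r$.
\end{proof}

\section{Open orbits from solid submodules}\label{sec:kronecker}

We exhibit a Kronecker module with many solid submodules. We then describe
this module, together with any list of such submodules, as an isolated
solution of a short system of matrix equations.

\subsection{An explicit Kronecker module}

Let $Q_3$ be the quiver with three arrows from vertex $1$ to vertex $2$.
We use the following two results.

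\begin{theorem}[{\cite[Theorems~5.4 and~5.7 and their proofs]{Enomoto}}]
\label{thm:enomoto}
A general representation of $Q_3$ of dimension vector $(3m,2m)$ has a
finite number $K_m$ of subrepresentations of dimension vector $(m,m)$, and
\[
 \log K_m\geq(1-\log2)m^2-O(m).
\]
\end{theorem}

Let $V$ be the space of polynomials in $t$ of degree less than $d$. The
\emph{osculating flag} at $z\in\C$ is the flag in $V$ given by the order of
vanishing at $z$. The osculating flag at $\infty$ is given by the degree.

\begin{theorem}[{\cite{MTV}; see also \cite[Section~1.1]{Sottile}}]
\label{thm:mtv}
Consider Schubert varieties in a Grassmannian of $V$, taken with respect to
the osculating flags at distinct points of $\mathbb R\cup\{\infty\}$. If
their codimensions add up to the dimension of the Grassmannian, then they
intersect transversally.
\end{theorem}

The point $\infty$ is reduced to a finite point by a real M\"obius
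transformation. Take $d=5m$, let $F_\infty\subseteq V$ be the space of
polynomials of degree less than $3m$, and put
\[
 F_0=V\cap t^{3m}\C[t],\qquad F_z=(t-z)^{2m}F_\infty\quad(z=1,2,3).
\]
For degree reasons, $V=F_z\oplus F_0$ for $z\in\{\infty,1,2,3\}$. Let $g_z$
be the projection onto $F_z$ along $F_0$. For $z=1,2,3$, the space $F_z$ is
the graph of the map $f_z=g_z-g_\infty:F_\infty\to F_0$. These three maps
make $V$ a representation of $Q_3$ of dimension vector $(3m,2m)$. Its
submodules are the subspaces stable under all four $g_z$.

\begin{proposition}\label{prop:explicit}
The module $V$ has exactly $K_m$ submodules $U$ of dimension vector
$(m,m)$, and each of them satisfies $\Hom_{Q_3}(U,V/U)=0$.
\end{proposition}

\begin{proof}
Consider the Schubert conditions
\begin{equation}\label{eq:schubert}
 \dim(U\cap F_z)\geq m\qquad(z=\infty,0,1,2,3)
\end{equation}
on $U\in\Gr(2m,V)$. The condition at $0$ has codimension $2m^2$, and the
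other four have codimension $m^2$. The total is $6m^2=\dim\Gr(2m,V)$.

The conditions at $\infty$ and $0$ say that $U=U_1\oplus U_2$, where
$U_1\subseteq F_\infty$ and $U_2\subseteq F_0$ have dimension $m$. The
condition at $z=1,2,3$ then says that $f_zU_1\subseteq U_2$. So the
solutions are the submodules of dimension vector $(m,m)$, and they satisfy
\eqref{eq:schubert} with equality.

The same description applies to five general subspaces of these dimensions,
which come from a general representation of $Q_3$. By Kleiman's
transversality theorem \cite{Kleiman} and Theorem~\ref{thm:enomoto}, the
intersection number of \eqref{eq:schubert} is $K_m$. By
Theorem~\ref{thm:mtv}, our five subspaces also give $K_m$ solutions.

At a solution $U$, the tangent space of the Schubert variety at $z$
consists of the linear maps $U\to V/U$ that send $U\cap F_z$ into
$(F_z+U)/U$. A module homomorphism commutes with the projections $g_z$ and
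$1-g_\infty$, so it lies in all five tangent spaces. It is zero by
transversality.
\end{proof}

\subsection{Multiplication systems}

We use equations of a single shape, which will be easy to encode.

\begin{definition}
A \emph{multiplication system} is a finite set $G$ with an element $1$,
together with a subset $\cR\subseteq G^3$ containing $(1,a,a)$ and
$(a,1,a)$ for all $a\in G$. Its variety of representations
$\Rep(G,\cR;V)$ consists of the maps $\rho:G\to\End V$ such that
$\rho(1)=1$ and $\rho(a)\rho(b)=\rho(c)$ for all $(a,b,c)\in\cR$.
\end{definition}

The group $\GL(V)$ acts by conjugation. A finite monoid presentation gives
a multiplication system with the same representations. To obtain it, add an
element for each initial subword of a relation, add the triples that build
these subwords letter by letter, and express $w=w'$ by the triple
$(w,1,w')$.

\begin{proposition}\label{prop:orbits}
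For every $\ell\geq1$ there is a multiplication system with
$|G|,|\cR|=O(\ell)$ such that, for every $m$ and $\dim V=5m$, the variety
$\Rep(G,\cR;V)$ has at least $K_m^\ell$ open orbits.
\end{proposition}

\begin{proof}
Take the monoid with generators
$\Delta,\Theta,\Theta',o,p,g_\infty,g_1,g_2,g_3$ and $c_i,u_i$ for
$1\leq i\leq\ell$, and with relations
\begin{gather}
 \Theta\Theta'=1,\qquad\Theta\Delta=\Delta\Theta^2,\qquad\Delta o=o,
 \label{eq:rel1}\\
 e^2=e,\qquad e\Delta=\Delta e
 \qquad(e\in\{o,p,g_\infty,c_1,\ldots,c_\ell\}),\label{eq:rel2}\\
 g_\infty g_z=g_\infty,\qquad\Theta^zp\,\Theta'^zg_z=g_z
 \qquad(z=1,2,3),\label{eq:rel3}\\
 u_ic_i=u_i,\qquad c_iu_i=c_i,\qquad u_ig_zu_i=g_zu_i
 \qquad(z=\infty,1,2,3).\label{eq:rel4}
\end{gather}
There are $O(\ell)$ relations of bounded length, so the associated system
has the required size.

Choose any submodules $U_1,\ldots,U_\ell$ as in
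Proposition~\ref{prop:explicit}. We define a representation on $V$, and
call a matrix \emph{diagonal} if it is diagonal in the basis $(t^k)$. Put
\[
 (\Delta f)(t)=f(2t),\qquad(\Theta f)(t)=f(t-1),\qquad\Theta'=\Theta^{-1}.
\]
Let $o$ and $p$ be the diagonal projections onto the constants and onto
$t^{2m}F_\infty$, and let the $g_z$ be as above. Then
$\Theta^zp\,\Theta^{-z}$ is a projection onto $F_z$. Choose a diagonal
projection $c_i$ whose kernel is a complement of $U_i$, and let $u_i$ be
the projection onto $U_i$ along $\ker c_i$. All the relations hold.

An operator commuting with $\Delta$ is diagonal, and a diagonal operator
commuting with $\Theta$ is scalar. Hence different tuples $(U_i)$ give
different orbits. To prove that the orbits are open, it suffices to show
that every lift of our representation to $\C[\varepsilon]/(\varepsilon^2)$
is conjugate to the constant lift. We mark the lifted operators by tildes.

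\textbf{Step 1: the operators $\Delta$ and $\Theta$.}
The eigenvalues $2^k$ of $\Delta$ are distinct. After conjugation,
$\tilde\Delta$ is therefore diagonal, with entries $\delta_k$ lifting
$2^k$. The idempotents in \eqref{eq:rel2} are then diagonal, and hence
constant. The relation $\Delta o=o$ gives $\delta_0=1$.

The operator $\tilde\Theta-1$ is nilpotent, so $\tilde N=\log\tilde\Theta$
is defined. It lifts $-d/dt$, and \eqref{eq:rel1} gives
$\tilde N\tilde\Delta=2\tilde\Delta\tilde N$. In coordinates,
\[
 (\delta_k-2\delta_j)\tilde N_{jk}=0.
\]
If $j\ne k-1$, the first factor is a unit, so $\tilde N_{jk}=0$. If
$j=k-1$, the second factor is a unit, so $\delta_k=2\delta_{k-1}$. Thus
$\tilde\Delta=\Delta$. A further diagonal conjugation gives
$\tilde N=-d/dt$, so that $\tilde\Theta$ and $\tilde\Theta'$ are constant.

\textbf{Step 2: the operators $g_z$.}
By \eqref{eq:rel3}, the operator $\tilde g_z$ takes values in
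$F_z[\varepsilon]$ and satisfies $g_\infty\tilde g_z=g_\infty$. Since
$g_\infty$ is injective on $F_z$, it follows that $\tilde g_z=g_z$.

\textbf{Step 3: the operators $u_i$.}
Drop the index $i$ and write $\tilde u=u+\varepsilon u'$. Then
\eqref{eq:rel4} gives
\[
 u'c=u',\qquad cu'=0,\qquad u'g_zu=(1-u)g_zu'.
\]
The last equation says that $u'$ induces a module homomorphism $U\to V/U$.
It vanishes by Proposition~\ref{prop:explicit}. Hence
$u'U\subseteq U\cap\ker c=0$. Since $u'$ also vanishes on $\ker c$, we get
$u'=0$.
\end{proof}

\section{Components of varieties of graded algebras}\label{sec:graded}

We encode a multiplication system first by vanishing products of matrices,
and then by a graded commutative algebra. The first encoding is the
classical one of von Staudt; see \cite{KPY} for its use with matrix
coordinates. In the second, we factor $V$ as a tensor product. This keeps
the dimension of the algebra proportional to $\dim V$.

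Fix $\ell$, put $m=\ell^3$, and let $(G,\cR)$ be the system of
Proposition~\ref{prop:orbits}.

\subsection{Rows and columns}

Define sets of row labels and column labels by
\[
 I=\{A_a,B_a,C_a\mid a\in G\},\qquad J=\{0,1,2\}\sqcup\cR.
\]
We call the following pairs \emph{incident}: the pairs $(A_a,2)$,
$(B_a,1)$, $(C_a,0)$ for $a\in G$, and the pairs $(A_b,r)$, $(B_c,r)$,
$(C_a,r)$ for $r=(a,b,c)\in\cR$. Let $\mathcal Y$ be the variety of tuples
of linear maps
\[
 \phi_i:V^3\to V\quad(i\in I),\qquad\psi_j:V\to V^3\quad(j\in J)
\]
such that $\phi_i\psi_j=0$ whenever $(i,j)$ is incident.

\begin{lemma}\label{lem:staudt}
The variety $\mathcal Y$ has at least $K_m^\ell$ pairwise disjoint nonempty
open subsets.
\end{lemma}

\begin{proof}
We construct a surjective morphism from an open subset of $\mathcal Y$ to
$\Rep(G,\cR;V)$. The result then follows from
Proposition~\ref{prop:orbits}. All the invertibility assumptions below are
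open conditions.

Assume that $(\psi_0,\psi_1,\psi_2):V^3\to V^3$ is invertible, and use it to
write all maps in blocks. By incidence, $\phi_{A_a}$, $\phi_{B_a}$ and
$\phi_{C_a}$ have zero third, second and first block, respectively. Assume
that their second, third and third blocks, respectively, are invertible.
Up to invertible factors on the left, these rows are then
\[
 (\alpha_a,-1,0),\qquad(\beta_a,0,-1),\qquad(0,\gamma_a,-1).
\]
Assume that the first block of $\psi_r$ is invertible for all $r\in\cR$.
The incidences with $r=(a,b,c)$ give $\beta_c=\gamma_a\alpha_b$. In
particular, $\gamma_1\alpha_a=\beta_a=\gamma_a\alpha_1$. Assume finally
that $\alpha_1$ and $\gamma_1$ are invertible. Then
$\alpha_c=\alpha_a\alpha_1^{-1}\alpha_b$ for $(a,b,c)\in\cR$, so
$\rho(a)=\alpha_1^{-1}\alpha_a$ is a representation.

Every representation $\rho$ arises in this way. Take the coordinate
inclusions for $\psi_0,\psi_1,\psi_2$, the displayed rows with
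$\alpha_a=\beta_a=\gamma_a=\rho(a)$, and the columns
$\psi_{(a,b,c)}=(1,\rho(b),\rho(c))^{\mathsf T}$.
\end{proof}

\subsection{A graded algebra of dimension \texorpdfstring{$O(\ell^3)$}{O(l\^{}3)}}

Let $Y=\C^{\ell^2}$, and identify $V$ with $\C^{5\ell}\otimes Y$. Write
$e_1,\ldots,e_{5\ell}$ for the standard basis of $\C^{5\ell}$. Take
variables $x_i$ for $i\in I$, and $t_{jk}$ for $j\in J$ and
$1\leq k\leq5\ell$. Let $P$ be the quotient of the polynomial ring in these
variables by the following monomials:
\begin{itemize}
\item the product of any two distinct $x$-variables or of any two distinct
$t$-variables;
\item the fourth power of any variable;
\item the products $x_it_{jk}$ for which $(i,j)$ is incident.
\end{itemize}
Give the $x$-variables degree $(1,0,0)$ and the $t$-variables degree
$(0,1,0)$. Let $X$ be the span of the $x_i$, and put
\[
 N=Y\oplus(X\otimes Y)\oplus V^3\oplus V,
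\]
with the summands in degrees $(0,0,1)$, $(1,0,1)$, $(0,1,1)$ and $(1,1,1)$.
A point $(\phi,\psi)\in\mathcal Y$ makes $N$ a graded $P$-module by
\begin{align*}
 x_i\cdot y&=x_i\otimes y,& t_{jk}\cdot y&=\psi_j(e_k\otimes y),\\
 x_i\cdot v&=\phi_i(v),&
 t_{jk}\cdot(x_i\otimes y)&=\phi_i\psi_j(e_k\otimes y),
\end{align*}
for $y\in Y$ and $v\in V^3$. The variables act by zero in all other cases.
These operators commute, and they satisfy the relations of $P$ by the
definition of $\mathcal Y$.

Let $\mu_{\phi,\psi}$ be the product on $H=P\oplus N$ for which $N^2=0$.
The graded space $H$ does not depend on $(\phi,\psi)$. There are $O(\ell)$
variables $x_i$ and $O(\ell^2)$ variables $t_{jk}$, so $\dim H=O(\ell^3)$.

We regard $H$ as $\mathbb Z$-graded by placing $H_{pqr}$ in degree
$p+7q+49r$. The top degree is $57$. Since $p,q\leq3$ on $H$, every
$\mathbb Z$-graded product on $H$ respects the triple grading.

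\begin{theorem}\label{thm:graded}
The graded space $H$ has dimension $O(\ell^3)$ and satisfies
\[
 \log\irr(\Com(H))\geq(1-\log2)\ell^7-O(\ell^6).
\]
\end{theorem}

\begin{proof}
Let $\cL$ be the space of products for which $x_it_{jk}=0$ whenever $(i,j)$
is incident. A point of $\Com(H)\cap\cL$ defines maps
\[
 \phi_i:H_{011}\to H_{111},\quad v\mapsto x_iv,\qquad
 \psi_j:\C^{5\ell}\otimes H_{001}\to H_{011},\quad e_k\otimes y\mapsto t_{jk}y.
\]
By associativity, these form a point of $\mathcal Y$. We obtain a morphism
$\Com(H)\cap\cL\to\mathcal Y$ that sends $\mu_{\phi,\psi}$ to
$(\phi,\psi)$. Pulling back the open sets of Lemma~\ref{lem:staudt} gives
$K_m^\ell$ disjoint open sets, each containing some $\mu_{\phi,\psi}$.

We claim that every product in $\Com(H)$ close to $\mu_{\phi,\psi}$ is
moved into $\cL$ by a graded change of basis close to the identity.
Put $s=\sum_ix_i$. For such a product, multiplication by $s$ gives
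bijections $H_{100}\to H_{200}\to H_{300}$. Define a product $*$ on
$H_{100}$ by $s(x*x')=xx'$. It is commutative with unit $s$. It is
associative because
\[
 s^2\bigl((x*x')*x''\bigr)=xx'x''.
\]
For $\mu_{\phi,\psi}$, the $x_i$ are a basis of orthogonal idempotents for
$*$. A close product therefore has such a basis $(\tilde x_i)$ close to
$(x_i)$, and $\tilde x_i\tilde x_{i'}=0$ for $i\ne i'$. In the same way,
$H_{010}$ has a basis $(\tilde t_{jk})$ close to $(t_{jk})$ in which
distinct elements have product zero.

The elements $\tilde x_i\tilde t_{jk}$ with $(i,j)$ not incident form a
basis of $H_{110}$, and their squares are nonzero. Both statements hold for
$\mu_{\phi,\psi}$ and persist for close products. Distinct elements of this
basis have product zero. If $(i,j)$ is incident, then
$\tilde x_i\tilde t_{jk}$ has product zero with every element of the basis,
so all its coordinates vanish. This proves the claim.

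Now apply Lemma~\ref{lem:trans} to the group of graded changes of basis
fixing $1$. It gives $\irr(\Com(H))\geq3^{-2(\dim H)^2}K_m^\ell$.
Theorem~\ref{thm:enomoto} with $m=\ell^3$ completes the proof.
\end{proof}

\section{From graded algebras to the Hilbert scheme}\label{sec:ungraded}

We tensor the homogeneous pieces of a graded algebra with modules over a
fixed truncated Veronese ring. The resulting algebra has no deformations of
negative degree, and its graded deformations remember the original algebra.

Fix $D$ and put $e=4D+2$. Let $S=\C[w_1,w_2,w_3,w_4]$ with its standard
grading. For $\lambda\in\mathbb Z$, put
\[
 M_\lambda=\bigoplus_{d\equiv2\lambda\bmod e}S_d,\qquad\cV=M_0.
\]
Then $\cV$ is a Veronese ring, and each $M_\lambda$ is a finitely generated
graded $\cV$-module. By a \emph{cocycle} on a commutative algebra we mean a
symmetric bilinear map $\varphi$ into a module such that
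\begin{equation}\label{eq:cocycle}
 u\varphi(v,x)-\varphi(uv,x)+\varphi(u,vx)-\varphi(u,v)x=0.
\end{equation}
The \emph{coboundary} of a linear map $\theta$ is
$(u,v)\mapsto u\theta(v)-\theta(uv)+\theta(u)v$. Cocycles modulo
coboundaries classify commutative square-zero extensions.

\subsection{Two vanishing results for a Veronese ring}

The first lemma is Schlessinger's argument \cite{Schlessinger}, restricted
to a bounded range of degrees.

\begin{lemma}\label{lem:veronese}
There is an integer $L\geq2D$, depending only on $D$, with the following
property. Let $0\leq\lambda,\lambda',\nu\leq D$, let $j\leq0$, and let $M'$
be a graded quotient module of $M_\nu$ that agrees with $M_\nu$ in degrees
at most $L$.
\begin{enumerate}
\item Every cocycle $\cV\times\cV\to M'$ of degree $j$ is the coboundary of
a map of degree $j$.
\item One has $\Ext^1_\cV(M_\lambda,M')_j=0$.
\item The space $\Hom_\cV(M_\lambda\otimes_\cV M_{\lambda'},M')_j$ is zero
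unless $j=0$ and $\nu=\lambda+\lambda'$. In that case it is spanned by
multiplication.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $M'=M_\nu$. The $e$th roots of unity act freely on
$\A^4\setminus\{0\}$. The quotient $U$ is the complement of the vertex in
$\Spec\cV$, and is smooth. The direct image of the structure sheaf is a sum
of line bundles on $U$, indexed by the characters and closed under tensor
products and duals. They have no first cohomology, because
$H^1(\A^4\setminus\{0\},\cO)=0$. Each $M_\lambda$ restricts to one of these
line bundles and is its module of sections. The tangent bundle of $U$ is a
sum of four of them.

Consider an extension of rings as in (1), or of modules as in (2). It
splits locally on $U$. The obstruction to a splitting on all of $U$ lies in
the first cohomology of a sum of the above line bundles, so it vanishes.
The outer terms of the extension equal their modules of sections on $U$,
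and hence so does the middle term. The extension therefore splits, and we
may take the homogeneous part of the splitting.

For (3), restriction to $U$ identifies the module of homomorphisms with
$M_{\nu-\lambda-\lambda'}$. This has no elements of negative degree. Since
$|2(\nu-\lambda-\lambda')|<e$, it has nonzero elements of degree zero only
if $\nu=\lambda+\lambda'$.

For general $M'$, write $\cV=\mathcal Q/\mathfrak a$ with $\mathcal Q$ a
graded polynomial ring. The obstruction group in (1) is the cokernel of
$\Der(\mathcal Q,M')\to\Hom_{\mathcal Q}(\mathfrak a,M')$. Fix a finite
graded presentation of $\mathfrak a$, the first three terms of a graded
free resolution of each $M_\lambda$, and a finite graded presentation of
each $M_\lambda\otimes_\cV M_{\lambda'}$. Choose $L\geq2D$ to bound the
degrees of the variables of $\mathcal Q$ and of all generators of these
free modules. In degrees $j\leq0$, the three groups are then computed from
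the part of $M'$ in degrees at most $L$.
\end{proof}

Fix $s>\max(L,2e)$ and put
\[
 K=(w_1,w_2)^s+(w_3,w_4)^s,\qquad B=S/K,\qquad
 K_\lambda=K\cap M_\lambda,\qquad\overline M_\lambda=M_\lambda/K_\lambda.
\]
The socle of $B$ lies in degree $2s-2$. We next show that truncation by $K$
creates no homomorphisms of negative degree.

\begin{lemma}\label{lem:truncation}
One has $\Hom_\cV(K_\lambda,\overline M_\nu)_j=0$ for all $\lambda,\nu$ and
all $j<0$.
\end{lemma}

\begin{proof}
A nonzero homomorphism $f$ has even degree, so we may assume $j\leq-2$.
We may also assume that $f$ is homogeneous for the $\mathbb Z^4$-grading,
of degree $\alpha$ with $\alpha_1+\cdots+\alpha_4=j$. By symmetry, it
suffices to show that $f$ vanishes on $K'\cap M_\lambda$, where
$K'=(w_1,w_2)^s$. This module is generated by its monomials of degree
$d_0$, where $s\leq d_0<s+e$ and $d_0\equiv2\lambda\bmod e$.

If $u,u'$ are such monomials and $w_iu=w_ku'$, then
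\begin{equation}\label{eq:exchange}
 w_if(u)=w_kf(u')\qquad\text{in }B.
\end{equation}
Indeed, by $\cV$-linearity the difference is annihilated by $S_{e-1}$. Its
degree is at most $s+e-2$, and $(s+e-2)+(e-1)\leq2s-2$. In view of the
socle degree of $B$, the difference is zero.

Suppose that $f(u)\ne0$ for one of these monomials. Choose $k$ with
$\alpha_k<0$, taking $k\in\{3,4\}$ if possible. Among the monomials $u$
with $f(u)\ne0$, choose one in which the exponent of $w_k$ is smallest.
Then $f(u)$ is a multiple of a nonzero monomial $v=uw^\alpha$ of $B$, so
$w_k$ divides $u$. Let $p$ be the degree of $v$ in $w_1,w_2$, and let $q$
be its degree in $w_3,w_4$. Then $p,q\leq s-1$, and at least one inequality
is strict. We find $i\ne k$ such that $w_iv\ne0$ in $B$ and
$u'=uw_i/w_k\in K'$.
\begin{itemize}
\item Suppose that $k\in\{3,4\}$. If $p<s-1$, take $i=1$. Otherwise
$q<s-1$, and we take the other element of $\{3,4\}$.
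\item Suppose that $k\in\{1,2\}$. Then $\alpha_3,\alpha_4\geq0$, so
$\alpha_1+\alpha_2\leq-2$. If $p<s-1$, take the other element of
$\{1,2\}$. Otherwise $q<s-1$ and $u$ has degree at least $s+1$ in
$w_1,w_2$, and we take $i=3$.
\end{itemize}
Now \eqref{eq:exchange} gives $f(u')\ne0$, contrary to the choice of $u$.
\end{proof}

\subsection{Deformations of the enlarged algebra}

Let $H$ lie in degrees $0,\ldots,D$, with $H_0=\C$. Put
\[
 R=\bigoplus_{\lambda=0}^DH_\lambda\otimes\overline M_\lambda
   \subseteq H\otimes B,\qquad n=\dim R\leq\dim B\cdot\dim H.
\]
We grade $R$ by the degree in $B$. A product $\mu\in\Com(H)$ makes $R$ a
graded subalgebra of $H\otimes B$; denote its product by $\hat\mu$. The
part of $R$ in degrees divisible by $e$ is the subalgebra
$\overline\cV=\overline M_0$. The action of $\overline\cV$ on $R$ does not
depend on $\mu$, and we call it the \emph{standard action}. Put
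$R'=R/R_{>L}$.

\begin{proposition}\label{prop:cocycles}
For the product $\hat\mu$, the following hold.
\begin{enumerate}
\item Every cocycle $R\times R\to R$ of degree $j<0$ is the coboundary of a
map of degree $j$.
\item Let $\cV'$ be the image of $\cV$ in $R'$. Let
$\varphi:\cV'\times R'\to R'$ be a bilinear map of degree zero that is
symmetric on $\cV'\times\cV'$ and satisfies \eqref{eq:cocycle} for
$u,v\in\cV'$ and $x\in R'$. Then $\varphi$ is the restriction of the
coboundary of a map $R'\to R'$ of degree zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) As a $\cV$-module, $R$ is a direct sum of modules $\overline M_\nu$,
to which Lemma~\ref{lem:veronese} applies. So the pullback of a cocycle
$\varphi$ to $\cV\times\cV$ is the coboundary of a map $\theta:\cV\to R$ of
degree $j$. For $u\in K_0$ and $v\in\cV$, this gives
$\theta(uv)=v\theta(u)$. Hence $\theta$ vanishes on $K_0$ by
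Lemma~\ref{lem:truncation}, and descends to $\overline\cV$. Extend it by
zero on the other summands of $R$ and subtract its coboundary. We may thus
assume that $\varphi$ vanishes on $\overline\cV\times\overline\cV$.

Next let $h$ run through a basis of $H_\lambda$, for each $\lambda\geq1$.
By \eqref{eq:cocycle}, the pullback of $\varphi$ to
$\cV\times(h\otimes M_\lambda)$ defines a class in
$\Ext^1_\cV(M_\lambda,R)_j$, which is zero. Thus
$\varphi(u,x)=u\theta(x)-\theta(ux)$ for a map
$\theta:h\otimes M_\lambda\to R$ of degree $j$. This map is $\cV$-linear on
$h\otimes K_\lambda$, so it vanishes there by Lemma~\ref{lem:truncation}.
These maps together define a map $R\to R$ that is zero on $\overline\cV$.
After subtracting its coboundary, $\varphi$ vanishes on
$\overline\cV\times R$.

Now \eqref{eq:cocycle} says that $\varphi$ is $\cV$-bilinear. It is zero by
Lemma~\ref{lem:veronese}(3).

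(2) Repeat the first two steps with $R'$ in place of $R$. Here the maps
$\theta$ have degree zero, so they vanish in degrees above $L$ and descend
to $R'$ automatically.
\end{proof}

Every product $\eta$ on $R$ is a sum of components $\eta^{(j)}$ that raise
the degree by $j$. Let $\cL$ be the affine space of products such that
\begin{enumerate}
\item[(i)] $\eta^{(j)}=0$ for $j<0$;
\item[(ii)] $\eta^{(0)}$ restricts to the standard action on
$\overline\cV\times R$ in total degrees at most $L$.
\end{enumerate}
Each $\hat\mu$ lies in $\cL$. In the next proof, $\Com_n$ and
$\Com_n\cap\cL$ carry the scheme structures given by their defining
equations.

\begin{proposition}\label{prop:slice}
The following hold.
\begin{enumerate}
\item There is a morphism of varieties $\pi:\Com_n\cap\cL\to\Com(H)$ with
$\pi(\hat\mu)=\mu$ for all $\mu$.
\item The action map $\GL_n\times(\Com_n\cap\cL)\to\Com_n$ is smooth at
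$(1,\hat\mu)$ for all $\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\eta\in\Com_n\cap\cL$. By (i), the product $\eta^{(0)}$ is
commutative and associative. By (ii), it induces a $\cV$-bilinear product
on $R'$. Lemma~\ref{lem:veronese}(3) shows that this product is the tensor
product of the multiplication of $S$ with a graded product $\pi(\eta)$ on
$H$. Explicitly,
\[
 \eta^{(0)}\bigl(h\otimes w_1^{2\lambda},\,h'\otimes w_1^{2\lambda'}\bigr)
 =\pi(\eta)(h,h')\otimes w_1^{2\lambda+2\lambda'}
\]
for $h\in H_\lambda$ and $h'\in H_{\lambda'}$ with
$\lambda+\lambda'\leq D$. This formula shows that $\pi$ is a morphism and
that $\pi(\eta)$ is commutative and associative. Its unit is $1$ by (ii).

(2) We check the infinitesimal lifting criterion. Let $(A,\mathfrak m)$ be
a local artinian $\C$-algebra with residue field $\C$, and let
$\mathfrak j$ be an ideal with $\mathfrak m\mathfrak j=0$ and
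$\mathfrak j\subseteq\mathfrak m$. Since $\GL_n$ is smooth, it suffices to
consider a product $\eta\in\Com_n(A)$ that reduces to $\hat\mu$ and lies in
$\cL$ modulo $\mathfrak j$. We must move $\eta$ into $\cL$ by a change of
basis $1+\theta$, where $\theta$ has coefficients in $\mathfrak j$. Such a
change of basis alters $\eta$ by the coboundary of $\theta$, up to sign.

For $j<0$, the component $\eta^{(j)}$ has coefficients in $\mathfrak j$.
In the part of degree $j$ of the associativity equation, each term has a
factor of negative degree. The other factor may therefore be replaced by
its reduction modulo $\mathfrak m$. What remains says that $\eta^{(j)}$ is
a cocycle for $\hat\mu$. By Proposition~\ref{prop:cocycles}(1), we can
arrange that (i) holds.

Now $\eta^{(0)}$ is commutative and associative. On $\cV'\times R'$ it
differs from the standard action by a map with coefficients in
$\mathfrak j$. By associativity, this map satisfies the hypotheses of
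Proposition~\ref{prop:cocycles}(2). A change of basis of degree zero
removes it and preserves (i).
\end{proof}

\begin{theorem}\label{thm:ungraded}
Put $\kappa=\dim B$, which depends only on $D$. For every $H$ in degrees
$0,\ldots,D$, there is $n\leq\kappa\dim H$ with
$c(n)\geq3^{-2n^2}\irr(\Com(H))$.
\end{theorem}

\begin{proof}
Take $n=\dim R$. For each component $Z$ of $\Com(H)$, put
$\cO_Z=\pi^{-1}(Z^\circ)$. These sets are pairwise disjoint and open in
$\Com_n\cap\cL$, and $\hat\mu\in\cO_Z$ for $\mu\in Z^\circ$. Smooth
morphisms are open. Hence Proposition~\ref{prop:slice}(2) shows that
$\GL_n\cO_Z$ contains a neighborhood of $\hat\mu$ in $\Com_n$. The result
follows from Lemma~\ref{lem:trans}.
\end{proof}

\subsection{The lower bound}

We combine Theorems~\ref{thm:graded} and~\ref{thm:ungraded}. Every loss
caused by Lemma~\ref{lem:trans} is of the form $\exp(O(n^2))$, and is
therefore negligible.

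\begin{theorem}\label{thm:lower}
There is $C_1>0$ such that $\log c(n)\geq C_1n^{7/3}$ for all sufficiently
large $n$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:ungraded} with $D=57$ to the spaces of
Theorem~\ref{thm:graded}. We obtain a constant $C$ and integers
$n_\ell\leq C\ell^3$ such that
\[
 \log c(n_\ell)\geq(1-\log2)\ell^7-O(\ell^6).
\]
Given a large $n$, take $\ell=\lfloor(n/C)^{1/3}\rfloor$. Then
$n_\ell\leq n$, and Lemma~\ref{lem:padding} gives
\[
 \log c(n)\geq(1-\log2)(n/C)^{7/3}-O(n^2).\qedhere
\]
\end{proof}

Together with Theorem~\ref{thm:upper}, this proves Theorem~A.

\begin{remark}
A component is called \emph{elementary} if its general algebra is local.
Every algebra in $\Com_n\cap\cL$ is local, since the elements of positive
degree form a nilpotent ideal of codimension one. The components counted in
Theorem~\ref{thm:ungraded} are therefore elementary. Consequently,
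$\Hilb^n(\A^n)$ has at least $\exp(C_1n^{7/3})$ elementary components for
infinitely many $n$.
\end{remark}

\begin{remark}
The two bounds balance the same quantities. In the upper bound we record
$a$ multiplication operators and a block of $b\times b$ products, where
$ab$ is of order $n$. These have about $an^2$ and $b^2n$ entries, and the
two numbers agree for $a=n^{1/3}$. In the lower bound, the maps $\phi_i$
are such operators and the maps $\psi_j$ form such a block. We leave open
whether $\log c(n)=O(n^{7/3})$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} S. R. Blackburn and K. R. McLean, \emph{The enumeration of
finite rings}, J. Lond. Math. Soc. (2) \textbf{106} (2022), 3240--3262.

\bibitem{CEVV} D. A. Cartwright, D. Erman, M. Velasco and B. Viray,
\emph{Hilbert schemes of 8 points}, Algebra Number Theory \textbf{3}
(2009), 763--795.

\bibitem{CM} A. Cohen and G. Moshkovitz, \emph{Structure vs. randomness for
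bilinear maps}, Discrete Anal. (2022), Paper No.~12.

\bibitem{CB} W. Crawley-Boevey, \emph{Subrepresentations of general
representations of quivers}, Bull. London Math. Soc. \textbf{28} (1996),
363--366.

\bibitem{DSW} H. Derksen, A. Schofield and J. Weyman, \emph{On the number
of subrepresentations of a general quiver representation}, J. Lond. Math.
Soc. (2) \textbf{76} (2007), 135--147.

\bibitem{Enomoto} H. Enomoto, \emph{Finiteness and growth of brick chain
filtrations}, arXiv:2609.10217.

\bibitem{Erman} D. Erman, \emph{Murphy's law for Hilbert function strata in
the Hilbert scheme of points}, Math. Res. Lett. \textbf{19} (2012),
1277--1281.

\bibitem{Flanders} H. Flanders, \emph{On spaces of linear transformations
with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier
elimination in algebraically closed fields}, Theoret. Comput. Sci.
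\textbf{24} (1983), 239--277.

\bibitem{Iarrobino} A. Iarrobino, \emph{Reducibility of the families of
$0$-dimensional schemes on a variety}, Invent. Math. \textbf{15} (1972),
72--77.

\bibitem{IE} A. Iarrobino and J. Emsalem, \emph{Some zero-dimensional
generic singularities; finite algebras having small tangent space},
Compositio Math. \textbf{36} (1978), 145--188.

\bibitem{JelElementary} J. Jelisiejew, \emph{Elementary components of
Hilbert schemes of points}, J. Lond. Math. Soc. (2) \textbf{100} (2019),
249--272.

\bibitem{JelPathologies} J. Jelisiejew, \emph{Pathologies on the Hilbert
scheme of points}, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem{Kleiman} S. L. Kleiman, \emph{The transversality of a general
translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem{KPY} L. K\"uhne, R. Pendavingh and G. Yashfe, \emph{Von Staudt
constructions for skew-linear and multilinear matroids}, Comb. Theory
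\textbf{3} (2023).

\bibitem{Makhlouf} A. Makhlouf, \emph{A comparison of deformations and
geometric study of varieties of associative algebras}, Int. J. Math. Math.
Sci. (2007), Article ID 18915.

\bibitem{Mazzola} G. Mazzola, \emph{The algebraic and geometric
classification of associative algebras of dimension five}, Manuscripta
Math. \textbf{27} (1979), 81--101.

\bibitem{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Schubert
calculus and representations of the general linear group}, J. Amer. Math.
Soc. \textbf{22} (2009), 909--940.

\bibitem{Neretin} Yu. A. Neretin, \emph{An estimate of the number of
parameters defining an $n$-dimensional algebra}, Math. USSR-Izv.
\textbf{30} (1988), 283--294.

\bibitem{Poonen} B. Poonen, \emph{The moduli space of commutative algebras
of finite rank}, J. Eur. Math. Soc. \textbf{10} (2008), 817--836.

\bibitem{SS} M. Satriano and A. P. Staal, \emph{Small elementary components
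of Hilbert schemes of points}, Forum Math. Sigma \textbf{11} (2023), e45.

\bibitem{Schlessinger} M. Schlessinger, \emph{Rigidity of quotient
singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem{Shafarevich} I. R. Shafarevich, \emph{Deformations of commutative
algebras of class $2$}, Leningrad Math. J. \textbf{2} (1991), 1335--1351.

\bibitem{Sims} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London
Math. Soc. (3) \textbf{15} (1965), 151--166.

\bibitem{Sottile} F. Sottile, \emph{Frontiers of reality in Schubert
calculus}, Bull. Amer. Math. Soc. \textbf{47} (2010), 31--71.

\end{thebibliography}

\end{document}
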